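\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The Curie--Weiss critical diffusion is the scaling limit\\
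of nearest-neighbour Ising dynamics in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In mean-field spin systems, tuned or self-organized, the critical
magnetization follows a diffusion with cubic drift. We prove that the same
equation governs a short-range system. For the Glauber dynamics of the critical
nearest-neighbour Ising model on a torus with $N$ sites in dimension $d\ge9$,
the magnetization divided by $N^{3/4}$ converges, on the time scale $\sqrt N$,
to the solution of $\dd X=-DgX^3\dd t+\sqrt{2D}\,\dd B$. The constants $D$ and
$g$ are positive and depend only on $d$. We also obtain the quartic equilibrium
law and identify $g$ as the amplitude of the critical isotherm.

\medskip
\noindent\emph{Keywords:} critical fluctuations $\cdot$ Glauber dynamics
$\cdot$ universality $\cdot$ finite-size scaling $\cdot$ stochastic
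localization $\cdot$ non-gradient systems
\end{abstract}

\section{Introduction}

Bak, Tang and Wiesenfeld \cite{BTW} proposed that large systems can reach a
critical point by themselves. To test this on a model, one needs a signature of
criticality. For mean-field spin systems the signature is known exactly: the sum
of $N$ spins is of order $N^{3/4}$, it moves on the time scale $\sqrt N$, and in
the limit it solves
\begin{equation}\label{sde}\tag{$\star$}
\dd X(t)=-Dg\,X(t)^3\,\dd t+\sqrt{2D}\,\dd B(t).
\end{equation}
At a tuned critical point this goes back to Dawson \cite{Daw}; see also
\cite{CDP}. Gorny \cite{Gor} found the same equation, with no tuning, in a
dynamical version of the model of Cerf and Gorny \cite{CG}. Collet, Gorny and
Kraaij \cite{CGK} then showed that its action functional gives the moderate
deviations of that model.

These systems live on the complete graph. Much of their interest comes from the
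belief that \eqref{sde} is universal, and also describes short-range
ferromagnets on a torus of dimension $d>4$. This was predicted by Br\'ezin and
Zinn-Justin \cite{BZ} at equilibrium and by Niel and Zinn-Justin \cite{NZ} for
the dynamics.

On the lattice, nonlinear dynamical limits have been proved when the range of
the interaction diverges \cite{FR,MW}. For the critical nearest-neighbour model
there are polynomial bounds on relaxation in $d=2$ \cite{LS} and in $d\ge5$
\cite{BD,Hu}. At equilibrium, Liu, Panis and Slade \cite{LPS} showed that the
magnetization on the torus is non-Gaussian slightly below $\beta_c$ when $d>4$.
The limit law has been identified for weakly coupled $\varphi^4$ models
\cite{MPS,Par} and for the Ising model on sparse random graphs \cite{PS}.

\smallskip

We derive \eqref{sde} from the \emph{nearest-neighbour} Ising dynamics, at the
infinite-volume critical temperature, in every dimension $d\ge9$. We know of no
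earlier derivation for a lattice model of fixed range.

Two obstacles have no counterpart in \cite{Gor,CGK}. First, the variables to be
averaged out form a whole critical field. We observe the spins through Gaussian
noise, show that the short wavelengths of the observation relax quickly, and
compare the resulting drift with the infinite-volume equation of state. Second,
the dynamics is non-gradient, so $D$ cannot be read from the quadratic variation
of the magnetization. We show that the local gradient of a slow observable is a
ground state of a certain quadratic form. Ferromagnetism makes this ground state
unique, and this forces $D$ to be constant.

The noisy observation is Eldan's stochastic localization \cite{Eld,CE}. Its
combination with the correlation inequality of Ding, Song and Sun \cite{DSS} is
due to Bauerschmidt and Dagallier \cite{BD}. The splitting into long and short
wavelengths is one step of Wilson's renormalization, in the spirit of
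\cite{GOVW}. Taking local limits of gradients comes from Varadhan's
non-gradient method \cite{Var}. Other borrowed ideas are credited where they are
used.

\smallskip

Section~\ref{s:model} defines the dynamics and states the theorem, which is
proved in Section~\ref{s:proof}. Appendix~\ref{app} collects the equilibrium
results on which we rely.

\section{Model and main result}\label{s:model}

\subsection{Notation and definitions}

We work on the torus $(\Z/L\Z)^d$, with $L$ even and $N=L^d$. Configurations on
it are also viewed as periodic configurations on $\Z^d$. For a site $x$, $|x|$
is its sup-distance to the origin, and $\Lambda_n=\{|x|\le n\}$.

For a vector $v$ indexed by the sites, $|v|$ is the Euclidean norm,
$|v|_\infty$ the maximum norm and $\bar v=N^{-1}\sum_xv_x$. The vector of ones
is $\one$. The operator norms on $\ell^2$ and $\ell^\infty$ are $\|\cdot\|$ and
$\|\cdot\|_\infty$. For matrices, $\le$ is the entrywise order, $\preceq$ the
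order of quadratic forms and $\circ$ the entrywise product. We set
\[
\nabla_xf=\tfrac12\big(f|_{\sigma_x=1}-f|_{\sigma_x=-1}\big).
\]
Constants $c,C>0$ depend only on $d$ and on the test functions and bounds fixed
in the statement at hand.

\subsection{Description of the model and main result}

For $\beta\ge0$ and a field $h=(h_x)$, the Ising measure on $\{-1,1\}^N$ is
\[
\mu_{\beta,h}(\sigma)=\frac1{Z_\beta(h)}
\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}\sigma_x\sigma_y+h\cdot\sigma\Big).
\]
Let $\beta_c$ be the critical point of $\Z^d$ and put $\mu_L=\mu_{\beta_c,0}$.
Let $\fm(a)$ be the magnetization on $\Z^d$ at $\beta_c$ in the uniform field
$a$.

In the heat-bath Glauber dynamics $(\sigma(t),t\ge0)$, each spin is resampled at
rate one from $\mu_L$, conditionally on the others. Put
$\hat\sigma_x=\tanh(\beta_c\sum_{y\sim x}\sigma_y)$ and
$c_x=1-\hat\sigma_x^2$. The generator and the Dirichlet form are
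\[
\cL f=\sum_x(\hat\sigma_x-\sigma_x)\nabla_xf,\qquad
\cE(f,f')=\sum_x\mu_L[c_x\nabla_xf\,\nabla_xf'],
\]
and we write $\cE(f)=\cE(f,f)$. Our observable is
$X_L(\sigma)=N^{-3/4}\sum_x\sigma_x$.

\begin{theorem}\label{thm}
Let $d\ge9$. There are $g,D\in(0,\infty)$, depending only on $d$, with the
following properties.
\begin{enumerate}
\item[(a)] $a/\fm(a)^3\to g$ as $a\downarrow0$.
\item[(b)] Under $\mu_L$, as $L\uparrow\infty$, $X_L$ converges in law and in
all moments to $\nu(\dd x)\propto e^{-gx^4/4}\dd x$.
\item[(c)] Suppose that the laws of $\sigma(0)$ have uniformly integrable
densities with respect to $\mu_L$, and that $X_L(\sigma(0))$ converges in law to
$\pi$. Then
\[
\Big(N^{-3/4}\sum_x\sigma_x(\sqrt N\,t),\ t\ge0\Big)
\]
converges weakly in the Skorokhod space to the solution of \eqref{sde} with
initial law $\pi$.
\end{enumerate}
\end{theorem}

Part (c) covers the stationary process, and also $\mu_L$ conditioned on $X_L$
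lying in a given open interval. Up to the values of the two constants, it is the
limit theorem of \cite{Gor}, with the same scalings of space and time. Part (b)
shows in particular that the critical susceptibility of the torus is asymptotic
to a constant times $L^{d/2}$.

The theorem is expected for all $d\ge5$. We use $d\ge9$ in
Lemma~\ref{l:tree} and to discard the error term of Proposition~\ref{p:H}. We do
not prove a lattice version of the moderate deviation principle of \cite{CGK}.

\section{Proof}\label{s:proof}

We identify the limit through its resolvent. The proof has four parts.
\begin{itemize}
\item Below $\beta_c$ we bound cumulants uniformly in the external field, and
deduce estimates on the noisy observation. See Sections~\ref{s:cum}
and~\ref{s:loc}.
\item We average out the short wavelengths and show that the remaining drift is
cubic. See Sections~\ref{s:av} and~\ref{s:exp}.
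\item We express the derivative of a slow observable with respect to $X_L$
through its local gradient. See Section~\ref{s:ibp}.
\item We show that the possible limits of this gradient form a line. See
Sections~\ref{s:pf} and~\ref{s:end}.
\end{itemize}

Throughout, $\eps=1/(1000d)$, $\ell$ is a large length and $\tau=\ell^{-2}$. The
torus is always \emph{admissible}, meaning that
$\ell^{1+\eps}\le L\le\ell^{11d}$. A quantity is \emph{negligible} if it is
$O(\ell^{-j})$ for every $j$. An event holds with \emph{overwhelming
probability} if it fails with probability $O(e^{-\ell^c})$.

For $0\le s\le\beta_c$, let $m_s(h)$, $A_s(h)$ and $\kappa_s(h)$ be the mean,
the covariance matrix and the third cumulant tensor of $\sigma$ under
$\mu_{\beta_c-s,h}$. Put $G_s=A_s(0)$. Let $Q$ be the adjacency matrix plus
$(2d+1)I$ and let $q=4d+1$, so that $I\preceq Q\preceq qI$ and $Q\one=q\one$. By
(A1) and Lemma~\ref{l:torus}, for $s\ge\tau$ and every real $h$,
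\begin{equation}\label{e:G}
0\le A_s(h)\le G_s,\qquad
G_s(0,x)\le\frac{Ce^{-c\sqrt s|x|}}{(1+|x|)^{d-2}},\qquad
\chi_s:=\sum_xG_s(0,x)\le\frac Cs.
\end{equation}

\subsection{Cumulants in an arbitrary field}\label{s:cum}

Fix $s\ge\tau$ and drop it from the notation. Let $\mu$ be $\mu_{\beta_c-s,h}$,
possibly with some spins pinned. For a free site $x$, put
$\mu^\pm=\mu(\cdot\mid\sigma_x=\pm1)$.

We use the disagreement coupling of \cite{BM}. Start with $x$ revealed. At step
$n$, choose an unrevealed free neighbour $w_n$ of a site where the two
configurations are known to differ. Sample $\sigma^+_{w_n}\ge\sigma^-_{w_n}$
from their respective conditional laws given the revealed spins. Let $\cF_n$ be
the filtration of this procedure and $n_*$ its number of steps. When it stops,
the two conditional laws of the remaining spins coincide, and we sample these
spins identically.

Then $\sigma^\pm$ has law $\mu^\pm$, and the set
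$\cD=\{z:\sigma_z^+\ne\sigma_z^-\}$ is $\cF_{n_*}$-measurable, with
$|\cD|\le n_*+1$. By \eqref{e:infl}:
\begin{itemize}
\item $\PR[z\in\cD]\le G(x,z)$. So $\E|\cD|\le\chi$, and a site $w$ is revealed
with probability at most $K(x,w)$, where $K=QG$.
\item The $n$-th increment of the martingale $\E[\sigma^\pm_z\mid\cF_n]$ is at
most $2G(w_n,z)$ in absolute value.
\end{itemize}
The martingale $\E[|\cD|\mid\cF_n]$ therefore has increments at most $2\chi$. On
$\{n_*\ge n\}$ it is at least $n/(2d)$. Azuma's inequality gives
\begin{equation}\label{e:tail}
\PR[n_*\ge n]\le Ce^{-cn/\chi^2}.
\end{equation}

The first lemma is an analogue of the tree-graph bound of \cite{AN}.

\begin{lemma}\label{l:tree}
For $s\ge\tau$, every real field $h$ and every vector $v$,
\[
\sum_{y,z}\Big(\sum_x\kappa_s(h)(x,y,z)\,v_x\Big)^2\le Cs^{-2}|v|^2.
\]
\end{lemma}

\begin{proof}
Let $m^\pm,A^\pm$ be the means and covariances under $\mu^\pm$, and let
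$p=\mu(\sigma_x=1)$. Then
\[
A=pA^++(1-p)A^-+p(1-p)(m^+-m^-)^{\otimes2},
\]
and only $p$ depends on $h_x$. Differentiating in $h_x$,
\[
|\kappa(x,y,z)|\le|A^+(y,z)-A^-(y,z)|+2G(x,y)G(x,z).
\]
Now $A^\pm(y,z)$ is the expected conditional covariance given $\cF_{n_*}$, plus
the expected sum of the products of the martingale increments. The first term is
the same for both signs. Hence
\[
|\kappa(x,y,z)|\le C\sum_wK(x,w)K(y,w)K(z,w).
\]
Put $b_w=\sum_xK(x,w)|v_x|$, so that $|b|\le C|v|/s$. The sum to be bounded is
at most $C\sum_{w,w'}b_wb_{w'}(K^2)(w,w')^2$. By \eqref{e:G},
$(K^2)(0,w)\le C(1+|w|)^{4-d}$, which is square summable for $d\ge9$.
\end{proof}

The second lemma is a quantitative form of complete analyticity \cite{DS}.

\begin{lemma}\label{l:an}
For real $h$ and complex $z$ with $|z|_\infty\le\ell^{-4-\eps}$, the map
$z\mapsto m_\tau(h+z)$ is holomorphic and
\[
|m_\tau(h+z)-m_\tau(h)|_\infty\le C\ell^2|z|_\infty.
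\]
\end{lemma}

\begin{proof}
Let $\alpha=10\chi|z|_\infty\le C\ell^{-2-\eps}$. We claim that, for every
pinning and every free site $x$,
\[
\mu^\pm[e^{z\cdot\sigma}]\ne0\qquad\text{and}\qquad
|\varsigma-1|\le\alpha,\quad\text{where }
\varsigma=\mu^+[e^{z\cdot\sigma}]/\mu^-[e^{z\cdot\sigma}].
\]
This implies $\mu[e^{z\cdot\sigma}]\ne0$. It also implies the lemma, since the
magnetization at $x$ in the field $h+z$ is
$(p\varsigma-1+p)/(p\varsigma+1-p)$, with $p=\mu(\sigma_x=1)$.

We argue by induction on the number of free sites. The measures $\mu^\pm$ have
fewer free sites, so $\mu^\pm[e^{z\cdot\sigma}]\neq0$. Consider the martingale
\[
\Pi_n=\E[e^{z\cdot\sigma^-}\mid\cF_{n\wedge n_*}]\big/\E[e^{z\cdot\sigma^-}].
\]
By induction, $|\Pi_{n+1}-\Pi_n|\le2\alpha|\Pi_n|$. So
$\E|\Pi_n|^j\le e^{Cj^2\alpha^2n}$ for $2\le j\le1/\alpha$. Moreover,
\[
\varsigma-1=\E\Big[\Pi_{n_*}\big(e^{2\sum_{w\in\cD}z_w}-1\big)\Big].
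\]
Let $n_0=\lceil\ell^{4+\eps/2}\rceil$ and $j=\ell^{\eps/2}$, so that
$\E|\Pi_{n_0}|^j\le2$. Separating the cases $|\Pi_{n_0}|\le2$ and
$|\Pi_{n_0}|>2$, we see that the event $\{n_*\le n_0\}$ contributes at most
\[
4|z|_\infty\big(2\E|\cD|+(n_0+1)2^{2-j}\big)\le9\chi|z|_\infty.
\]
By the Cauchy--Schwarz inequality and \eqref{e:tail}, its complement contributes
at most
\[
C|z|_\infty\sum_{n>n_0}n\,e^{(C\alpha^2+2|z|_\infty-c\ell^{-4})n}
\le|z|_\infty.
\]
This closes the induction.
\end{proof}

\subsection{Noisy observation and its linearization}\label{s:loc}

Sample $\sigma$ from $\mu_L$. With $B$ an independent Brownian motion in $\R^N$,
observe
\[
h_s=sQ\sigma+Q^{1/2}B_s,\qquad0\le s\le\beta_c.
\]
From now on $\cF_s$ is the filtration of $h$. Since $\sigma_x^2=1$, Bayes'
formula shows that the law of $\sigma$ given $\cF_s$ is $\mu_{\beta_c-s,h_s}$.
The process solves $\dd h_s=Qm_s(h_s)\dd s+Q^{1/2}\dd W_s$ for an
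$\cF_s$-Brownian motion $W$. It can be restarted at any time from any field.

For a function $f$ of the spins, let $\gamma_s=\Cov(f,\sigma\mid\cF_s)$. This is
the gradient of $\E[f\mid\cF_s]$ as a function of $h_s$. Write $A_s$ and
$\kappa_s$ for the values at $h_s$. From
$\dd\E[f\mid\cF_s]=\gamma_s\cdot Q^{1/2}\dd W_s$ and It\^o's formula,
\begin{equation}\label{e:ito}
\dd\gamma_s=-A_sQ\gamma_s\,\dd s+\dd(\text{martingale}),\qquad
\dd A_s=-A_sQA_s\,\dd s+\kappa_s(\cdot,\cdot,Q^{1/2}\dd W_s).
\end{equation}
As in \cite{MS}, we study the derivative of this flow.

\begin{lemma}\label{l:jac}
Start $h$ at a time $s_0\ge\tau$ from an arbitrary field. Let
$\dot U_s=QA_sU_s$ with $U_{s_0}=v$. Then $A_sU_s$ and $\gamma_s\cdot U_s$ are
martingales, $\E U_s=v+(s-s_0)QA_{s_0}v$, and
\[
\E|U_s|^2\le C(s/s_0)^2|v|^2,\qquad
\E|U_s-\E U_s|^2\le Cs\,(s/s_0)^2|v|^2.
\]
For the process started at time $0$,
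\begin{equation}\label{e:grad}
\E|\gamma_s|^2\le Cs^{-2}\cE(f)\qquad(\tau\le s\le\beta_c).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:ito}, the drifts of $Y_s=A_sU_s$ and of $\gamma_s\cdot U_s$ vanish.
Lemma~\ref{l:tree} gives $\frac{\dd}{\dd s}\E|Y_s|^2\le Cs^{-2}\E|U_s|^2$. Since
$U_s=v+\int_{s_0}^sQY_{s'}\dd s'$ and $\E|Y_s|^2$ is increasing,
\[
s^{-2}\E|U_s|^2\le C\big(s_0^{-2}|v|^2+\E|Y_s|^2\big).
\]
As $|Y_{s_0}|\le C|v|/s_0$, Gronwall's lemma gives
$\E|Y_s|^2\le C|v|^2/s_0^2$, and then
$\E|Y_s-Y_{s_0}|^2\le Cs|v|^2/s_0^2$. Integration in $s$ yields the statements
on $U$.

At time $\beta_c$ the conditional law of $\sigma$ is a product measure. So
\begin{equation}\label{e:prod}
\gamma_{\beta_c}(x)=\cosh^{-2}(h_{\beta_c}(x))\,\E[\nabla_xf\mid\cF_{\beta_c}],
\end{equation}
and $\E|\gamma_{\beta_c}|^2\le C\cE(f)$. The identity
$\gamma_{s_0}\cdot v=\E[\gamma_{\beta_c}\cdot U_{\beta_c}\mid\cF_{s_0}]$ holds
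for every $v$. Hence
$|\gamma_{s_0}|^2\le Cs_0^{-2}\E[|\gamma_{\beta_c}|^2\mid\cF_{s_0}]$, which
proves \eqref{e:grad}.
\end{proof}

\subsection{Averaging out the short wavelengths}\label{s:av}

In this section and the next, $m$, $A$ and $G$ stand for $m_\tau$, $A_\tau$ and
$G_\tau$. Let $r=\ell^{1-6\eps}$, and let $P$ be the square of the operator that
averages over translates of $\Lambda_r$. Put
\[
R=\tau Q(I-P),\qquad\delta=\ell^{-1+\eps},\qquad\delta'=\ell^{-1+\eps/2},
\qquad T=\log^2\ell.
\]
Then $0\preceq R\preceq q\tau I$, $\|R\|_\infty\le2q\tau$ and $R\one=0$.

\paragraph{Heuristics.} We shall split the observation as $h_\tau=\zeta+\eta$,
where $\zeta$ is smooth at scale $r$. The conditional law of $\eta$ given
$\zeta$ is reversible for
\begin{equation}\label{e:lang}
\dd\eta(u)=\big[-\eta(u)+R\,m(\zeta+\eta(u))\big]\dd u+(2R)^{1/2}\dd B_u.
\end{equation}
The matrix $A$ has norm of order $1/\tau$, but it should be this large only on
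smooth vectors, which $R$ almost annihilates. If so, \eqref{e:lang} is a
contraction. Averages over $\eta$ are then analytic in $\zeta$ and do not feel
the size of the torus.

\paragraph{Contraction.} Let $\xi(u)=\int_0^ue^{u'-u}(2R)^{1/2}\dd B_{u'}$.

\begin{definition}
A field $h$ is \emph{regular} if $|m(h)|_\infty\le2\delta'$ and
$\|RA(h)\|\le\ell^{-\eps/3}$. Let $\Omega$ be the event that, for all $u\le T$,
every $h$ with $|h-\xi(u)|_\infty\le2\tau\delta$ is regular.
\end{definition}

\begin{lemma}\label{l:reg}
The event $\Omega$ has overwhelming probability.
\end{lemma}

\begin{proof}
With overwhelming probability, $\xi$ moves by less than $\tau\delta$ in maximum
norm on each interval of a time grid of mesh $\ell^{-8}$. So we may fix $u$,
write $\xi=\xi(u)$, and treat all $h$ with $|h-\xi|_\infty\le3\tau\delta$.

\emph{Step 1: $A(h)$ is close to $G$ at short distances.} We use the notation of
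Lemma~\ref{l:cl}. The vector $\xi$ is centred Gaussian, with covariance
$\preceq q\tau I$. Each coordinate of $m$ and of $m^{V,\lambda}$ is an odd
function of the field. It is $C$-Lipschitz for the Euclidean norm, because
$\sum_xG(0,x)^2\le C$. So its value at $\xi$ exceeds $\delta'$ in absolute value
with probability at most $2e^{-c\ell^\eps}$. By a union bound and Markov's
inequality, with overwhelming probability,
\[
|\xi|_\infty\le\delta',\qquad|m(\xi)|_\infty\le\delta',\qquad
\sum_{x,z,V}\rho^{xz}(V)\,|V|\int_0^1
1_{\{|m^{V,\lambda}(\xi)|_\infty>\delta'\}}\,\dd\lambda\le1.
\]
We work on this event; the rest of the proof is deterministic. By
\eqref{e:holder}, replacing $\xi$ with $h$ changes each of these magnetizations
by at most $C\ell^{-1+\eps/3}\le\delta'$. In particular
$|m(h)|_\infty\le2\delta'$. Let $A=A(h)$ and $n=\lceil\ell^{1-3\eps}\rceil$.
Lemma~\ref{l:cl} gives, for every $x$,
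\begin{equation}\label{e:sat}
\sum_{z:|z-x|\le n}(G-A)(x,z)
\le C\delta^2\sum_{|z|\le n}(G^2)(0,z)+C\le C\delta^2n^4.
\end{equation}

\emph{Step 2: a short-range part of $A$ is smooth.} Start the process of
Section~\ref{s:loc} from $h$ at time $\tau$, and run it up to
$s=\ell^{-2+8\eps}$. Put $\tilde A=\E A_s$. Then $0\le\tilde A\le G_s$, and
$0\preceq\tilde A\preceq A$ by the law of total covariance.

The kernel $\Xi(x,z)=\prod_i(1-|x_i-z_i|/n)_+$ is positive semidefinite with
unit diagonal. So $\tilde A\circ\Xi\preceq A\circ\Xi$. Bounding norms by row and
column sums, we get from \eqref{e:G} and \eqref{e:sat}
\begin{gather*}
\|\tilde A-\tilde A\circ\Xi\|\le Cs^{-3/2}/n,\qquad
\|A\circ\Xi-G\circ\Xi\|\le C\delta^2n^4,\\
\|P(G\circ\Xi)-(PG)\circ\Xi\|\le C\frac rn\sum_{|x|\le2n}G(0,x)\le Crn.
\end{gather*}
The infrared bound (A5) gives
$\|((I-P)G)\circ\Xi\|\le\|(I-P)G\|\le Cr^2$. Each of these four bounds is at
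most $C\ell^{-\eps}/s$. Hence $\|(I-P)\tilde A(I-P)\|\le C\ell^{-\eps}/s$. Since
$0\preceq\tilde A\preceq(C/s)I$, it follows that
\[
\|(I-P)\tilde A\|\le C\ell^{-\eps/2}/s.
\]

\emph{Step 3: back to $A$.} By Lemma~\ref{l:jac}, for every $v$,
\[
Av=\E[A_sU_s]=\tilde A\,\E U_s+\E[A_s(U_s-\E U_s)].
\]
So $|(I-P)Av|\le C(\ell^{-\eps/2}+\sqrt s)|v|/\tau$, and
$\|RA\|\le\ell^{-\eps/3}$ for large $\ell$.
\end{proof}

\paragraph{The effective drift.} For $\Phi\in\R^N$ put $\zeta=q\tau\Phi$, and
let $\eta^\zeta$ be the solution of \eqref{e:lang} started from $0$. Define
\[
H(\Phi)=q\tau\Big(\bar\Phi-\E\big[1_\Omega\,\bar m(\zeta+\eta^\zeta(T))\big]\Big).
\]
This function is odd and translation invariant.

\begin{lemma}\label{l:H}
Let $|\Phi|_\infty\le2/\ell$ and $\varrho=\ell^{-2-3\eps}$.
\begin{enumerate}
\item[(a)] On $\Omega$, for every solution of \eqref{e:lang} with
$|\eta(0)|_\infty\le1$, the field $\zeta+\eta(u)$ is regular for
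$u\in[T/2,T]$, and $|\eta(T)-\eta^\zeta(T)|$ is negligible.
\item[(b)] The map $w\mapsto H(\Phi+w)$ extends holomorphically to
$|w|_\infty<\varrho$, and there $|H(\Phi+w)-H(\Phi)|\le C\tau|w|_\infty$.
\item[(c)] If $\Phi$ is constant, the values of $H(\Phi)$ on two admissible tori
differ by a negligible amount.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $|\zeta|_\infty\le\tau\delta$, and that $y=\eta-\xi$ solves
$\dot y=-y+Rm(\zeta+\xi+y)$.

(a) On $\Omega$, whenever $|y|_\infty\ge\tau\delta$, \eqref{e:holder} gives
\[
|Rm(\zeta+\xi+y)|_\infty\le C\tau(\delta'+|y|_\infty^{1/3})
\le\tfrac12|y|_\infty.
\]
So $|y(u)|_\infty\le\max\{\tau\delta,e^{-u/2}|y(0)|_\infty\}$. Hence
$\zeta+\eta^\zeta(u)$ is regular on all of $[0,T]$. On $[T/2,T]$, so is every
point of the segment joining it to $\zeta+\eta(u)$. On that interval
$|\eta-\eta^\zeta|$ therefore decays at exponential rate at least $1/2$.

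(b) Work on $\Omega$, and put $h(u)=\zeta+\eta^\zeta(u)$ and $M_u=RA(h(u))$.
Since $N$ is at most a fixed power of $\ell$,
\[
\|M_{u_1}\cdots M_{u_j}\|_\infty\le\min\{C^j,\sqrt N\ell^{-j\eps/3}\}
\le C'2^{-j}.
\]
Expanding in series, we see that the propagator of $-I+M_u$ over an interval of
length $u$ has $\|\cdot\|_\infty$-norm at most $C'e^{-u/2}$.

Replace $\zeta$ with $\zeta+z$, where $z=q\tau w$. The change $\Delta$ in
$\eta^\zeta$ solves
\[
\dot\Delta=(-I+M_u)\Delta+M_uz
+R\big[m(h+z+\Delta)-m(h)-A(h)(z+\Delta)\big],\qquad\Delta(0)=0.
\]
As long as $|z+\Delta|_\infty\le\ell^{-4-2\eps}$, Lemma~\ref{l:an} and Cauchy's
estimate bound the last term by $C\ell^{-\eps}|z+\Delta|_\infty$. Variation of
constants then gives $|\Delta|_\infty\le C|z|_\infty\le C\ell^{-4-3\eps}$, so the
constraint persists up to time $T$. The solution is holomorphic in $w$, and a
further use of Lemma~\ref{l:an} gives the bound on $H$.

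(c) By translation invariance, we may replace $1_\Omega\bar m$ in the definition
of $H$ with $m_0$, the magnetization at the origin, at a negligible cost. Let
$n=\ell^{1+\eps}/4$. As $R$ has range at most $2r+1$, the noises $\xi,\xi'$ on
the two tori can be coupled to agree on $\Lambda_n$.

Compare both tori with the free box $\Lambda_n$. By \eqref{e:bc} and (A2), for
$x\in\Lambda_{n/2}$ and all fields $h,h'$,
\[
|m_x(h)-m'_x(h')|\le\sum_{z\in\Lambda_n}G(x,z)|h_z-h'_z|+e^{-\ell^c}.
\]
Let $e(u)=\max_{x\in\Lambda_n}e^{-c_1|x|/\ell}|y_x(u)-y'_x(u)|$, with $c_1$
small. Since $|y|_\infty,|y'|_\infty\le2q\tau$, the sites outside
$\Lambda_{n/4}$ contribute at most $e^{-\ell^c}$. For the other sites we use the
equation for $y$, the last display and \eqref{e:G}. This gives
$e(u)\le e^{-\ell^c}+C\int_0^ue$. By Gronwall's lemma $e(T)$ is negligible, and
so is the difference of the two values of $m_0$.
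\end{proof}

\subsection{Expansion of the effective drift}\label{s:exp}

Sample $\sigma$ from $\mu_{\beta_c,a\one}$. Given $\sigma$, let $\zeta$ and
$\eta$ be independent Gaussian vectors. Their means are $a\one+\tau QP\sigma$
and $R\sigma$, and their covariances are $\tau QP$ and $R$. Put
\[
h=\zeta+\eta,\qquad\Phi=\zeta/(q\tau),\qquad
\phi=\bar\Phi=\bar h/(q\tau),\qquad\psi=\Phi-\phi\one.
\]
For $a=0$, the pair $(\sigma,h)$ has the law of $(\sigma,h_\tau)$. By Bayes'
formula, $\sigma$ given $(\zeta,\eta)$ has law $\mu_{\beta_c-\tau,h}$. The law of
$\eta$ given $\zeta$ is the centred Gaussian law of covariance $R$, reweighted by
$Z_{\beta_c-\tau}(\zeta+\eta)$. It is thus reversible for \eqref{e:lang}.

The variable $\phi-\bar\sigma-a/(q\tau)$ is centred Gaussian with variance
$1/(q\tau N)$. By (A5), each $\psi_x$ is sub-Gaussian with variance parameter
$C(r^{2-d}+\ell^2r^{-d})$. So, with overwhelming probability,
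\begin{equation}\label{e:psi}
|\psi|_\infty\le p_\ell:=\ell^{1.01-d/2}.
\end{equation}

\begin{lemma}\label{l:cond}
Suppose that $|\Phi|_\infty\le2/\ell$ with overwhelming probability. Then
$q\tau(\phi-\E[\bar m(h)\mid\zeta])-H(\Phi)$ is negligible in $L^2$. Moreover,
for smooth $F$ with $|F|,|\nabla F|\le N$,
\[
\E\big|\Cov(F(h),\bar m(h)\mid\zeta)\big|
\le2\ell^{-\eps/3}N^{-1/2}\,\E|\nabla F(h)|+\text{negligible}.
\]
\end{lemma}

\begin{proof}
Run \eqref{e:lang} in its stationary state given $\zeta$, and let $\cP_u$ be its
semigroup. We have $|\eta(0)|_\infty\le1$ with overwhelming probability. By
Lemma~\ref{l:H}(a), $\cP_T\bar m$ differs from $\phi-H(\Phi)/(q\tau)$ by a
quantity negligible in $L^2$. This proves the first claim, and shows that
$\Cov(F,\cP_T\bar m\mid\zeta)$ is negligible in $L^1$. By reversibility,
\[
\Cov(F,\bar m-\cP_T\bar m\mid\zeta)
=\int_0^T\E[R\nabla F\cdot\nabla\cP_u\bar m\mid\zeta]\,\dd u.
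\]
The derivative of $\eta(u)$ in the initial direction $R\nabla F$ is $Rv(u)$,
where $\dot v=(-I+AR)v$ and $v(0)=\nabla F$. Here $A$ is evaluated at
$\zeta+\eta(u)$. So the integrand equals $N^{-1}\E[\one\cdot ARv(u)\mid\zeta]$.

By Lemma~\ref{l:H}(a) and stationarity, $\zeta+\eta(u)$ is regular on all of
$[0,T]$ with overwhelming probability. In that case
$|\one\cdot ARv(u)|\le\sqrt N\ell^{-\eps/3}e^{-u/2}|\nabla F|$. Otherwise we use
$|v(u)|\le Ne^{CT}$, which leaves a negligible contribution.
\end{proof}

Let $a_\tau(\phi)$ be the solution $a$ of $\fm(a)+a/(q\tau)=\phi$. It is odd in
$\phi$, and (A3) gives
\begin{equation}\label{e:cube}
c\phi^3\le a_\tau(\phi)\le C\phi^3\qquad(0\le\phi\le1/\ell).
\end{equation}

\begin{proposition}\label{p:H}
On every admissible torus, for $|\phi|\le1/\ell$, $\bar\psi=0$ and
$|\psi|_\infty\le p_\ell$,
\[
|H(\phi\one+\psi)-a_\tau(\phi)|\le C\ell^{4.03-d}(|\phi|+p_\ell).
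\]
\end{proposition}

\begin{proof}
By Lemma~\ref{l:H}(b) and Cauchy's estimates, the second and third derivatives
of $H$ are bounded by $C\tau/\varrho$ and $C\tau/\varrho^2$, as multilinear
forms on $\ell^\infty$. The first derivative at $\phi\one$ vanishes in the
direction $\psi$, by translation invariance. The second derivative vanishes at
$0$, since $H$ is odd. Hence, for $|\phi|\le3/(2\ell)$,
\begin{equation}\label{e:flat}
|H(\phi\one+\psi)-H(\phi\one)|\le C\tau\varrho^{-2}p_\ell^2(|\phi|+p_\ell)
\le C\ell^{4.03-d}(|\phi|+p_\ell).
\end{equation}

It remains to estimate $H(\phi_0\one)$ for $|\phi_0|\le1/\ell$. By
Lemma~\ref{l:H}(c), we may do so on a torus with $L\ge\ell^{10d}$. There we use
the construction above with $a=a_\tau(\phi_0)$.

The function $N^{-1}\log Z_{\beta_c}(a\one)$ is within $C/L$ of the
infinite-volume pressure. The derivative $\fm$ of the pressure is
$1/3$-H\"older, by (A3) and concavity. Chernoff's bound with parameter
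$N\ell^{-7d}$ therefore gives
\[
\PR[|\bar\sigma-\fm(a)|>\ell^{-2d}]\le2\exp\big(N(C/L-\ell^{-9d}/2)\big).
\]
So $|\phi-\phi_0|\le2\ell^{-2d}$ with overwhelming probability. On the other
hand $\E\bar m(h)=\E\bar\sigma$, so that $a=q\tau\,\E[\phi-\bar m(h)]$. By
Lemma~\ref{l:cond}, $a-\E H(\Phi)$ is negligible. We conclude with
\eqref{e:psi}, \eqref{e:flat} and Lemma~\ref{l:H}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}(a)]
The function $\phi\mapsto H(\phi\one)$ is odd, holomorphic and bounded by $1$ on
the disc of radius $\varrho$. Let $\phi_+=\ell^{-2.1}$. On $[0,\phi_+]$, it
differs from its Taylor polynomial of degree $99$ by at most
$2\ell^{-9}(\phi/\phi_+)^{100}$.

By Proposition~\ref{p:H}, \eqref{e:cube} and $d\ge9$, this polynomial is bounded
by $C\phi_+^3$ on $[0,\phi_+]$. Its $j$-th coefficient is therefore
$O(\phi_+^{3-j})$. So there are $b_\ell$ and $g_\ell=O(1)$ such that
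\[
a_\tau(\phi)=b_\ell\phi+g_\ell\phi^3
+O\big(\phi^5/\phi_+^2+\ell^{-4.97}\phi\big)\qquad(p_\ell\le\phi\le\phi_+).
\]
Taking $\phi=\ell^{-2.45}$ and using \eqref{e:cube}, we get
$|b_\ell|\le C\ell^{-4.9}$. In this range
$\fm(a_\tau(\phi))=\phi\,(1+O(\ell^{-2}))$. Hence
\[
a/\fm(a)^3=g_\ell+O(\ell^{-0.1})\qquad\text{whenever }
\ell^{-2.4}\le\fm(a)\le\tfrac12\ell^{-2.2}.
\]
For $\ell=2^j$, consecutive windows overlap and the errors are summable. So
$a/\fm(a)^3$ converges. Its limit $g$ is positive and finite by (A3).
\end{proof}

\subsection{Integration by parts along the magnetization}\label{s:ibp}

From now on $a=0$. Given $L$, we take $\tau\in[\tau_L,2\tau_L]$, where
$\tau_L=L^{-2/(1+\eps)}$. All estimates are uniform in this choice. Define the
following functions of $h=h_\tau$, and a derivative acting on such functions:
\[
\tilde X=N^{1/4}\phi,\qquad\Sigma=q\tau N^{3/4}(\phi-\bar m(h)),\qquad
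\partial=q\tau N^{-1/4}\sum_x\frac{\partial}{\partial h_x}.
\]
Then $\partial\tilde X=1$, and $\tilde X-X_L$ is Gaussian with vanishing
variance. The density of $h$ is proportional to
$e^{-h\cdot Q^{-1}h/(2\tau)}Z_{\beta_c-\tau}(h)$. So, for smooth $F$ such that
$F$ and $\partial F$ grow at most polynomially,
\begin{equation}\label{e:ibp}
\E[\partial F]=\E[F\Sigma].
\end{equation}

By \eqref{e:holder} and Chernoff's bound with parameter $cN\ell^{-3}$, we have
$|\bar\sigma|\le1/(2\ell)$ with overwhelming probability. Thus
Lemma~\ref{l:cond} and Proposition~\ref{p:H} apply. For $d\ge9$ we have
$\sqrt N\ell^{4.03-d}\le\ell^{-0.4}$ and $N^{1/4}p_\ell\le1$. Hence, outside an
event of negligible probability,
\begin{equation}\label{e:score}
|\phi|\le1/\ell\quad\text{and}\quad
\E[\Sigma\mid\zeta]=N^{3/4}a_\tau(N^{-1/4}\tilde X)
+O\big(\ell^{-0.4}(1+|\tilde X|)\big).
\end{equation}
The main term is comparable to $\tilde X^3$ by \eqref{e:cube}. By
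Theorem~\ref{thm}(a), it equals $g\tilde X^3+o(1)$ when $\tilde X$ is bounded.
The exceptional event can be ignored in the expectations below, because each
moment of $\tilde X$ and $\Sigma$ is at most a power of $\ell$.

\begin{proof}[Proof of Theorem~\ref{thm}(b)]
Note that $\tilde X$ is a function of $\zeta$. Taking $F=\tilde X^{2j+1}$ in
\eqref{e:ibp} gives
\[
c\,\E\tilde X^{2j+4}\le(2j+1)\E\tilde X^{2j}+o(1)(1+\E\tilde X^{2j+2}).
\]
So every moment stays bounded. Now take $F=\theta(\tilde X)$ with
$\theta\in C_c^\infty(\R)$. Every limit law satisfies
$\E\theta'(X)=\E[gX^3\theta(X)]$ for all such $\theta$, and is therefore $\nu$.
\end{proof}

We now fix $\tau$ according to the next lemma.

\begin{lemma}\label{l:row}
One can choose $\tau\in[\tau_L,2\tau_L]$ so that
$\E|q\tau A_\tau(h_\tau)\one-\one|^2=o(N)$.
\end{lemma}

\begin{proof}
By translation invariance, $\E A_s\one=\alpha(s)\one$ for a scalar $\alpha(s)$.
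Take $F=\Sigma$ in \eqref{e:ibp}. Using \eqref{e:score}, the moment bounds, and
Lemma~\ref{l:cond} with $F=\bar m$,
\[
q\tau\sqrt N\,(1-q\tau\alpha(\tau))=\E\Sigma^2
=\E\big[\E[\Sigma\mid\zeta]^2\big]+\E\Var(\Sigma\mid\zeta)
\le C+C\ell^{-\eps/3}\tau\sqrt N.
\]
So $\alpha(s)=(1+o(1))/(qs)$ uniformly on $[\tau_L,2\tau_L]$. By \eqref{e:ito}
and $Q\succeq I$,
\[
-\alpha'(s)=N^{-1}\E[A_s\one\cdot QA_s\one]
\ge q\alpha(s)^2+N^{-1}\E|A_s\one-\alpha(s)\one|^2.
\]
Integrating over $[\tau_L,2\tau_L]$, we find that the last term has average
$o(\tau_L^{-2})$. It is thus $o(\tau_L^{-2})$ at some point of the interval.
\end{proof}

\begin{proposition}\label{p:slope}
There are continuous functions $J^s\ge0$ on $\{-1,1\}^{\Z^d}$, for
$0<s<\beta_c$, with the following property. Let $f_L$ be translation invariant,
with $|f_L|\le C$ and $\cE(f_L)\le CN^{-1/2}$. Put
$\omega^L=N^{3/4}\nabla_0f_L$. Then, for $\theta\in C_c^\infty(\R)$,
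\[
\limsup_{L\uparrow\infty}\Big|
\mu_L\big[f_L\,(gX_L^3\theta(X_L)-\theta'(X_L))\big]
-\mu_L\big[\theta(X_L)\,\omega^LJ^s\big]\Big|\le C\sqrt s.
\]
\end{proposition}

\begin{proof}
Note that $\mu_L[(\omega^L)^2]\le C$. Let $\gamma$ be associated with $f_L$, and
put
\[
I(s)=qsN^{-1/4}\,\E[\theta(\tilde X)\,\gamma_s\cdot\one].
\]

\emph{Step 1: the first expectation is $I(\tau)+o(1)$.} Let
$F=\E[f_L\mid\cF_\tau]$ and apply \eqref{e:ibp} to $\theta(\tilde X)F$:
\[
I(\tau)=\E\big[F\,(\theta(\tilde X)\E[\Sigma\mid\zeta]-\theta'(\tilde X))\big]
+\E\big[\theta(\tilde X)\Cov(F,\Sigma\mid\zeta)\big].
\]
By Lemma~\ref{l:cond} and \eqref{e:grad}, the last term is at most
$C\ell^{-\eps/3}\tau N^{1/4}\E|\gamma_\tau|+o(1)=o(1)$. In the first term we use
\eqref{e:score}, and then replace $F$ with $f_L$ and $\tilde X$ with $X_L$.

\emph{Step 2: from $\tau$ to a fixed $s$.} Start $U$ from $\one$ at time $\tau$.
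By Lemma~\ref{l:jac},
\[
I(\tau)-I(s)=qN^{-1/4}\,\E[\theta(\tilde X)\,\gamma_s\cdot(\tau U_s-s\one)],
\]
where
\[
\tau U_s-s\one=\tau(U_s-\E[U_s\mid\cF_\tau])
+\frac{s-\tau}q\,Q(q\tau A_\tau\one-\one).
\]
By Lemmas~\ref{l:jac} and~\ref{l:row}, this vector has $L^2$ norm at most
$Cs\sqrt N(\sqrt s+o(1))$. With \eqref{e:grad}, we obtain
$|I(\tau)-I(s)|\le C\sqrt s+o(1)$.

\emph{Step 3: $I(s)$ is local.} Now start $U$ from $\one$ at time $s$. By
Lemma~\ref{l:jac}, \eqref{e:prod} and translation invariance,
\[
I(s)=\E[\theta(\tilde X)\,\omega^L\,\Gamma],\qquad
\Gamma=qs\cosh^{-2}(h_{\beta_c}(0))\,U_{\beta_c}(0).
\]
For $s'\ge s$ we have $0\le QA_{s'}\le QG_s$. So $\Gamma\ge0$, and $\Gamma$ is
bounded in terms of $s$ alone. Hence
$I(s)=\mu_L[\theta(X_L)\omega^LJ^{s,L}]+o(1)$, with
$J^{s,L}=\E[\Gamma\mid\sigma]$.

Expand $U_{\beta_c}(0)$ in iterated integrals of the matrices $QA_{s'}$. The
kernel $QG_s$ has exponential tails, uniformly in $L$. So, up to a uniformly
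small error, only finitely many terms and finitely many matrix entries matter.
By \eqref{e:bc} and (A4), each entry is uniformly close to its value in a large
free box $\Lambda_n$ with the same field. Given $\sigma$, the law of the process
$h$ on $\Lambda_n$ depends only on the spins in $\Lambda_{n+1}$, and not on $L$.
Therefore $J^{s,L}$ is uniformly approximated, to any accuracy, by local
functions independent of $L$. It follows that $\sup|J^{s,L}-J^s|\to0$ for a
continuous function $J^s\ge0$.
\end{proof}

\subsection{Uniqueness of the limiting gradient}\label{s:pf}

By (A4) there is a unique Gibbs measure $\mu_\infty$ at $\beta_c$. It is tail
trivial, and $\mu_L\to\mu_\infty$ locally.

We need a discrete Bochner formula, of the kind used in \cite{BCDP}. Let
$\omega$ be a function on the torus that does not depend on $\sigma_0$, and let
$\omega_x$ be its translate by $x$. Fix $x\ne y$ and condition on all other
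spins. Let $\pi_{ij}$ be the conditional probability that
$(\sigma_x,\sigma_y)=(i,j)$, and put $S=\sum_{i,j}\pi_{ij}^{-1}$. At $(i,j)$ we
have $\sigma_x-\hat\sigma_x=2i\,\pi_{-i,j}/(\pi_{ij}+\pi_{-i,j})$, and similarly
for $y$. Therefore
\[
\pi_{ij}(\sigma_x-\hat\sigma_x)(\sigma_y-\hat\sigma_y)
=\frac{4ij}{S+(e^{4\beta_cij1_{x\sim y}}-1)/\pi_{-i,-j}}
=:\frac{4ij}S-\pi_{ij}\,b_{xy}.
\]
This defines a local function $b_{xy}=b_{yx}$, positive if $x\sim y$ and zero
otherwise. The local function $w_{xy}=16/S$ lies in $[c,C]$. Summing over $i$
and $j$,
\[
\mu_L[(\sigma_x-\hat\sigma_x)(\sigma_y-\hat\sigma_y)\,\omega_x\omega_y]
=\mu_L[w_{xy}\nabla_y\omega_x\nabla_x\omega_y]-\mu_L[b_{xy}\omega_x\omega_y].
\]
For $L\le\infty$, define the symmetric form
\[
\cQ_L(\omega,\omega')=\mu_L[c_0\omega\omega']
+\sum_{x\ne0}\mu_L[w_{0x}\nabla_x\omega\nabla_x\omega']
-\sum_{x\sim0}\mu_L[b_{0x}\,\omega_x\,\omega'].
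\]
Since
$2\nabla_y\omega_x\nabla_x\omega_y\le(\nabla_y\omega_x)^2+(\nabla_x\omega_y)^2$,
we obtain for finite $L$
\begin{equation}\label{e:boch}
N\cQ_L(\omega,\omega)\ge
\mu_L\Big[\Big(\sum_x(\sigma_x-\hat\sigma_x)\omega_x\Big)^2\Big]\ge0.
\end{equation}
If $\omega=\nabla_0f$ with $f$ translation invariant, then
$\nabla_y\omega_x=\nabla_x\omega_y$. In that case the first inequality is an
equality, and $N\cQ_L(\omega,\omega)=\mu_L[(\cL f)^2]$.

Let $\cW$ be the space of functions independent of $\sigma_0$ for which the
squared norm $\mu_\infty[\omega^2]+\sum_x\mu_\infty[c_x(\nabla_x\omega)^2]$ is
finite. Let $\cN$ be the set of $\omega\in\cW$ such that
$\cQ_\infty(\omega,\omega')=0$ for all local $\omega'\in\cW$.

\begin{lemma}\label{l:pf}
Either $\cN=\{0\}$, or $\cN$ is spanned by a function $\omega^*$ that is almost
surely positive.
\end{lemma}

\begin{proof}
Local functions are dense among all functions of finite norm. Indeed, a function
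orthogonal to them is $L^2$-orthogonal to $(1-\cL)f$ for every local $f$, and
these functions are dense \cite[Thm.~I.3.9]{Lig}. Setting $\sigma_0=1$ is a
bounded operation, so local functions are also dense in $\cW$. By
\eqref{e:boch}, it follows that $\cQ_\infty\ge0$ on $\cW$, and that
$\cN=\{\omega:\cQ_\infty(\omega,\omega)=0\}$.

As $b_{0x}\ge0$, we have
$\cQ_\infty(|\omega|,|\omega|)\le\cQ_\infty(\omega,\omega)$. So $\cN$ contains
the positive and negative parts of its elements.

Let $\omega\in\cN$ be nonnegative, and test it against
$\omega'=(1-n\omega)_+$. The first term of $\cQ_\infty(\omega,\omega')$ is at
most $1/n$, and all other terms are nonpositive. Letting $n\uparrow\infty$ gives
$\mu_\infty[w_{0x}\nabla_x\omega\,\nabla_x1_{\{\omega=0\}}]=0$ for each
$x\neq0$. So $\{\omega=0\}$ is invariant under spin flips, up to null sets. By
tail triviality, it has probability $0$ or $1$.

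Every nonzero element of $\cN$ thus has a strict sign. In particular the linear
functional $\omega\mapsto\mu_\infty[\omega]$ is injective on $\cN$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm}(c)}\label{s:end}

\paragraph{Limits of the resolvent.} Fix $\lambda>0$ and a nonzero
$k\in C_c^\infty(\R)$. Let
\begin{equation}\label{e:res}
f_L=(\lambda-\sqrt N\cL)^{-1}k(X_L),\qquad\omega^L=N^{3/4}\nabla_0f_L.
\end{equation}
Then $f_L$ is translation invariant, $|f_L|\le C$, $|\cL f_L|\le CN^{-1/2}$ and
$\cE(f_L)\le CN^{-1/2}$. So $\mu_L[(\omega^L)^2]\le C$, and the equality case of
\eqref{e:boch} gives $\cQ_L(\omega^L,\omega^L)\le CN^{-1/2}$. Together, these
two bounds give $\sum_x\mu_L[(\nabla_x\omega^L)^2]\le C$.

Every subsequence has a further subsequence along which, for all
$\theta\in C_c^\infty(\R)$ and all local $F$,
\[
\mu_L[\theta(X_L)f_L]\to\int\theta f\,\dd\nu,\qquad
\mu_L[\theta(X_L)\omega^LF]\to\mu_\infty[\omega^\theta F],
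\]
for some $f\in L^\infty(\nu)$ and $\omega^\theta\in L^2(\mu_\infty)$.

We claim that $\omega^\theta\in\cN$. Let
$\theta_L=\theta(X_L-N^{-3/4}\sigma_0)$, so that
$|\nabla_x\theta_L|\le CN^{-3/4}$. The adjoint of $\nabla_x$ maps local
functions to local functions, by a formula that does not depend on $L$. So
$\nabla_x\omega^\theta$ is the weak limit of $\theta_L\nabla_x\omega^L$, and
$\omega^\theta\in\cW$ by lower semicontinuity.

Let $\omega'\in\cW$ be local. Since
$\sum_x|\nabla_x\theta_L|^2\le CN^{-1/2}$, the factor $\theta_L$ can be moved
from one argument to the other:
\[
\cQ_\infty(\omega^\theta,\omega')=\lim\cQ_L(\theta_L\omega^L,\omega')
=\lim\cQ_L(\omega^L,\theta_L\omega').
\]
The last limit is zero, by the Cauchy--Schwarz inequality for the nonnegative
form $\cQ_L$. This proves the claim.

Test \eqref{e:res} against $\theta(X_L)$, using
$N^{3/4}\nabla_0\theta(X_L)=\theta'(X_L)+o(1)$. Also apply
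Proposition~\ref{p:slope}. We obtain the two relations
\begin{align}
\lambda\int f\theta\,\dd\nu+\mu_\infty[c_0\,\omega^{\theta'}]
&=\int k\theta\,\dd\nu,\label{e:flux}\\
\int f\,(gx^3\theta-\theta')\,\dd\nu
&=\lim_{s\downarrow0}\mu_\infty[J^s\omega^\theta].\label{e:slope}
\end{align}
The left side of \eqref{e:slope} vanishes for all $\theta$ only if $f$ is
constant.

\paragraph{The constant $D$.} If all $\omega^\theta$ were zero, then $f$ would
be constant and equal to $k/\lambda$, which is impossible. So
$\cN=\R\omega^*$ by Lemma~\ref{l:pf}. By \eqref{e:slope}, the limit
\[
j_*=\lim_{s\downarrow0}\mu_\infty[J^s\omega^*]\in[0,\infty)
\]
exists. It does not depend on $k$, on $\lambda$ or on the subsequence.

If $j_*=0$, then $f$ is constant for every $\lambda$. But the spectral theorem
gives
\[
\mu_L[(\lambda f_L-k(X_L))^2]\le\sqrt N\,\cE(k(X_L))/\lambda
\le\sup|k'|^2/\lambda.
\]
We would get $\Var_\nu k\le\sup|k'|^2/\lambda$ for every $\lambda$, a
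contradiction. We may therefore define
\[
D=\mu_\infty[c_0\omega^*]/j_*\in(0,\infty).
\]

Let $\cG\theta=D(\theta''-gx^3\theta')$ be the generator of \eqref{sde}. Since
$\omega^{\theta'}$ is a multiple of $\omega^*$, \eqref{e:flux} and
\eqref{e:slope} combine into
\[
\int f\,(\lambda-\cG)\theta\,\dd\nu=\int k\theta\,\dd\nu.
\]
So $f$ is a bounded weak solution, hence a classical solution, of
$(\lambda-\cG)f=k$. The diffusion does not explode, so this solution is unique:
$f=(\lambda-\cG)^{-1}k$. In particular the whole sequence converges.

\paragraph{Convergence of the process.} Take $\theta=k$. We have shown that the
Stieltjes transform of the spectral measure of $k(X_L)$ for $-\sqrt N\cL$
converges to that of $k$ for $-\cG$. So these measures converge vaguely. By
polarization and approximation, for $t>0$ and bounded continuous $k_1,k_2$,
\[
\mu_L\big[k_1(X_L)\,e^{t\sqrt N\cL}k_2(X_L)\big]
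\to\int k_1\,e^{t\cG}k_2\,\dd\nu.
\]
Expanding the square, we deduce that, for bounded continuous $k$,
\[
\mu_L\Big[\big(e^{t\sqrt N\cL}k(X_L)-(e^{t\cG}k)(X_L)\big)^2\Big]\to0.
\]
The densities of the laws of $\sigma(\sqrt Nt)$ remain uniformly integrable. So
the Markov property gives convergence of the finite-dimensional distributions.

By uniform integrability, it is enough to prove tightness for the stationary
process. We use the forward--backward decomposition of Lyons and Zheng
\cite{LZ}. On a bounded time interval, it writes the increments of
$X_L(\sigma(\sqrt Nt))$ as half the difference of the increments of two
martingales. These are the Dynkin martingales of $X_L$ for the process and for
its time reversal. Both have jumps at most $2N^{-3/4}$, and their predictable
quadratic variations grow at rate at most $4$. They are therefore tight, with
continuous limits, and so is the process. \qed

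\appendix
\section{Appendix: equilibrium estimates}\label{app}

\subsection{Known results}

We use freely the inequalities of Griffiths, FKG, GHS and Simon--Lieb. We also
use the following results. In (A2)--(A4), $d\ge5$ and the model is on $\Z^d$.
\begin{itemize}
\item[(A1)] \cite{DSS} Consider a finite Ising ferromagnet, with magnetization
$m(h)$ and covariance $A(h)$ in the field $h$. Let $h_x\in[-\infty,\infty]$ and
$a_x\in[0,\infty]$, never both infinite. Then, entrywise,
\[
m(h+a)-m(h-a)\le2m(a),\qquad0\le A(h)\le A(0).
\]
\item[(A2)] \cite{DP} For $0\le s\le\beta_c$,
$\langle\sigma_0\sigma_x\rangle_{\beta_c-s}\le C(1+|x|)^{2-d}e^{-c\sqrt s|x|}$.
\item[(A3)] \cite{ABF,AF} For $0\le a\le1$, $ca^{1/3}\le\fm(a)\le Ca^{1/3}$.
\item[(A4)] \cite{EGPS} With plus boundary condition and zero field,
$\langle\sigma_0\rangle^+_{\Lambda_n,\beta_c}\le C/n$.
\item[(A5)] \cite{FSS} Let $\Delta$ be the Laplacian of a torus with $L$ even.
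For $\beta>0$, $a\in\R$ and $\bar v=0$,
\[
\mu_{\beta,a\one}[e^{v\cdot\sigma}]
\le\exp\big(v\cdot(-\Delta)^{-1}v/(2\beta)\big).
\]
\end{itemize}

Let $G$ denote the zero-field two-point function. Taking $a$ infinite at one
site $w$ in (A1), we get, for any field and any pinning of other sites,
\begin{equation}\label{e:infl}
0\le\mu[\sigma_z\mid\sigma_w=1]-\mu[\sigma_z\mid\sigma_w=-1]\le2G(w,z).
\end{equation}
In a box $\Lambda$ with any field, all boundary conditions, including the free
one, lie between plus and minus. By (A1) and GHS, any two of them can be coupled
so that
\begin{equation}\label{e:bc}
\PR[\sigma_x\ne\sigma_x']\le\langle\sigma_x\rangle^+_\Lambda
\le C\sum_{u\in\partial\Lambda}G(x,u),
\end{equation}
where the middle term is taken in zero field.

\begin{lemma}\label{l:torus}
On an admissible torus, the bound (A2) holds for $s\ge\tau$. Moreover, for any
nearest-neighbour couplings in $[0,\beta_c]$ and any real fields,
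\begin{equation}\label{e:holder}
|m(h)-m(h')|_\infty\le C\big(|h-h'|_\infty^{1/3}+1/L\big).
\end{equation}
\end{lemma}

\begin{proof}
By the Simon--Lieb inequality in $\Lambda_{L/3}$, the two-point function of the
torus exceeds that of $\Z^d$ by at most $CLe^{-c\sqrt sL}$. Since
$\sqrt sL\ge L^{\eps/2}$, this term is absorbed by decreasing $c$.

By (A1) and monotonicity, the left side of \eqref{e:holder} is at most twice the
magnetization of the torus at $\beta_c$ in the uniform field
$a=|h-h'|_\infty$. Comparing with the free box $\Lambda_{L/3}$ through
\eqref{e:bc} and (A4), we bound this magnetization by $\fm(a)+C/L$. Now apply
(A3).
\end{proof}

\subsection{A lower bound on covariances}

The next lemma is a form of the random current expansion \cite{Aiz} that allows
fields of both signs. Fix $\beta\le\beta_c$. For a set $V$ of sites, let
$m^{V,\lambda}(h)$ be the magnetization when the couplings on the edges touching
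$V$ are multiplied by $\lambda\in[0,1]$.

\begin{lemma}\label{l:cl}
There are weights $\rho^{xz}(V)\ge0$ with
$\sum_V\rho^{xz}(V)|V|=(G^2)(x,z)$ such that, for every real $h$,
\[
G(x,z)-A(h)(x,z)\le C\sum_V\rho^{xz}(V)\,|V|
\Big(|h|_\infty^2+\int_0^1|m^{V,\lambda}(h)|_\infty^2\,\dd\lambda\Big).
\]
\end{lemma}

\begin{proof}
For two independent copies $\sigma,\sigma'$, we have
$A(h)(x,z)=\frac12\E[(\sigma_x-\sigma'_x)(\sigma_z-\sigma'_z)]$. Expand each
edge factor $e^{\beta(\sigma_u\sigma_w+\sigma'_u\sigma'_w)}$ in a power series,
with index $n_{uw}$. Let $V$ be the connected component of $x$ in
$\{n_{uw}>0\}$.

A term vanishes unless $\sigma'=-\sigma$ on $V$. In that case the field cancels
on $V$. The sum over the spins of $V$ is then nonnegative, and by parity it
vanishes if $z\notin V$. Resumming outside $V$ gives
\[
A(h)(x,z)=\sum_V W^{xz}(V)\big(Z_{V^c}(h)/Z(h)\big)^2.
\]
Here $W^{xz}\ge0$ does not depend on $h$, and $Z_{V^c}$ is the free partition
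function of the complement of $V$. Let $\rho^{xz}(V)$ be the summand at $h=0$.

Repeat the expansion at $h=0$ with the extra factor $\sigma_w\sigma_w'$. This
factor equals $-1$ if $w\in V$, and averages to zero otherwise. Hence
$\sum_{V\ni w}\rho^{xz}(V)=G(x,w)G(w,z)$, which gives the first claim.

Finally, turn off the couplings touching $V$. The logarithm of
$Z(h)Z_{V^c}(0)/(Z(0)Z_{V^c}(h))$ equals
\[
\sum_{w\in V}\log\cosh h_w+\beta\int_0^1\sum_{uw\text{ touching }V}
\big(\langle\sigma_u\sigma_w\rangle^{V,\lambda}_h
-\langle\sigma_u\sigma_w\rangle^{V,\lambda}_0\big)\,\dd\lambda.
\]
By (A1), each bracket is at most $m_u^{V,\lambda}(h)\,m_w^{V,\lambda}(h)$. We
conclude with $1-e^{-2y}\le2y$.
\end{proof}

\end{document}
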